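\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
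\numberwithin{equation}{section}

\begin{document}
\title[Cocycle rigidity of general parabolic actions]
{Cocycle rigidity of general parabolic actions, and its classification in $SL(n,\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary representation of a linear semisimple Lie group $G$, and let $U$, $Y$ be any two linearly independent commuting nilpotent elements of its Lie algebra. We prove that the cocycle equation $Uh=Yg$ in smooth vectors has a common smooth solution whenever the decay exponent of $\pi$ along $U$ exceeds $2$. If the exponent exceeds $1$, an obstruction can only come from the first cohomology of a subgroup locally isomorphic to $SO(3,1)$ or $SU(2,1)$. Both thresholds are sharp.

For every simple group of higher rank and every lattice, this gives cocycle rigidity of all unipotent actions of dimension at least two outside three explicit families. There are no exceptions in the split groups $E_6$, $E_7$, $E_8$. For $SL(n,\RR)$, $n\geq 3$, we determine exactly which connected unipotent groups of dimension at least two are cocycle rigid on the space of lattices, and we find new counterexamples. We also exhibit compact quotients, in particular of $SL(3,\RR)$, on which all these groups are cocycle rigid.

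The proof inverts $U$ formally and shows that an obstruction generates a finite dimensional representation of a Lie algebra strictly larger than $\mathfrak{sl}(2,\RR)$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Algebraic actions of higher rank}
Let $G$ be a connected semisimple Lie group and $\Gamma$ a lattice in $G$. A connected subgroup $A$ acts on $G/\Gamma$ by left translations. Two classes of such actions are basic in rigidity theory:
\begin{itemize}
\item the (partially) hyperbolic examples, where $A$ lies in an $\RR$-split Cartan subgroup;
\item the parabolic examples, where $A$ is unipotent.
\end{itemize}
For a single flow the cohomological equation has infinitely many obstructions. Katok and Spatzier \cite{KS1} discovered that they disappear for hyperbolic actions of higher rank: every smooth cocycle is smoothly cohomologous to a constant. This is now known for very general partially hyperbolic actions \cite{W4}. The proofs use exponential mixing and the stable and unstable foliations. A parabolic action has neither.

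The parabolic theory starts with the solution of the cohomological equation of the horocycle flow by Flaminio and Forni \cite{FF}. Mieczkowski \cite{Mi} studied the upper triangular unipotent groups of $SL(2,\RR)\times SL(2,\RR)$ and $SL(2,\CC)$. Ram\'irez \cite{Ra} proved cocycle rigidity when the first of these is embedded in a larger group. Wang \cite{W1,W2} considered two commuting root vectors in $SL(n,\RR)$ and in other split groups. She proved rigidity when they embed in $\mathfrak{sl}(2,\RR)\times\RR$, and she found counterexamples for the other pairs of root vectors of $SL(n,\RR)$. Discrete actions were treated in \cite{TW}, and the same algebraic condition underlies the local rigidity theorems of \cite{W3}.

To our knowledge, outside $SL(2,\CC)$ all positive results require one generator $Y$ to commute with a copy of $\mathfrak{sl}(2,\RR)$ containing another generator $U$. Then $Y$ acts separately on each family of Flaminio--Forni obstructions. A general commuting pair has no such structure. The simplest example is a regular nilpotent matrix $U$ with $Y=U^2$. In $SL(3,\RR)$ this pair arises in Ravotti's work on perturbations of unipotent flows \cite{Rav}.

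In this paper we treat arbitrary commuting pairs. The argument has three steps.
\begin{enumerate}
\item A polynomial version of the higher rank trick of \cite{KS1} removes the obstructions in the principal series of $SL(2,\RR)$. It does not see the infinitely many obstructions in the discrete series.
\item We adjoin $U^{-1}$ to the enveloping algebra. Modulo smooth vectors, a discrete series obstruction behaves like an Eichler integral: it spans a finite dimensional $\mathfrak{sl}(2,\RR)$-module. We show that the first obstruction of a cocycle spans a finite dimensional module over a strictly larger Lie algebra $\fl$.
\item Unless $\fl$ is simple of real rank one, $U$ is joined to the opposite nilpotent element by a chain of commuting nilpotent elements of $\fl$. A solution can be carried along this chain, so the obstruction vanishes.
\end{enumerate}
The rank one case which is left over produces counterexamples, and they are not generated by root subgroups.

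\section{Background, definitions, and statement of results}
\subsection{Preliminaries on cocycles}
Throughout, $G$ is a connected linear semisimple Lie group with Lie algebra $\fg$, and $(\pi,\cH)$ is a unitary representation of $G$ on a separable Hilbert space, with space of smooth vectors $\cH^\infty$. A subalgebra of $\fg$ is \emph{unipotent} if all its elements are nilpotent in $\fg$.

A \emph{cocycle} of a subalgebra $\fb$ is a linear map $\omega:\fb\to\cH^\infty$ such that
\[
X\omega(X')-X'\omega(X)=\omega([X,X']).
\]
It is a \emph{coboundary} if $\omega(X)=Xf$ for some $f\in\cH^\infty$. The quotient space is $H^1(\fb,\cH^\infty)$. We say that $\fb$ is \emph{cocycle rigid on $G/\Gamma$} if this space vanishes for $\cH=L^2_0(G/\Gamma)$, the functions of mean zero. For compact $G/\Gamma$ and unipotent $\fb$, this says that every $C^\infty$ cocycle with values in $\CC$ over the action of $\exp\fb$ is $C^\infty$ cohomologous to a constant. On noncompact quotients smoothness is understood in the sense of smooth vectors, as in \cite{W1}.

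\begin{definition}
Consider the pairs $(\tau,\delta)$, where $\tau$ is a finite dimensional representation of $G$ with finite kernel and $\delta>0$, such that
\begin{equation}\label{eq:decay}
\abs{\langle\pi(x)v,w\rangle}\leq C\norm{\tau(x)}^{-\delta}\norm{v}_s\norm{w}_s,\qquad x\in G,\quad v,w\in\cH^\infty,
\end{equation}
for some constant $C$ and some Sobolev norm $\norm{\cdot}_s$. For nilpotent $U\neq0$ let $d_\tau(U)$ be the largest $d$ with $\tau(U)^d\neq0$. The \emph{decay exponent} $\kappa_\pi(U)$ is the supremum of $\delta\,d_\tau(U)$ over these pairs, and is $0$ if there is no such pair.
\end{definition}
Thus smooth matrix coefficients are $O(\abs{t}^{-\kappa})$ along $\exp(tU)$ for all $\kappa<\kappa_\pi(U)$.

A \emph{commuting pair} is a pair $(U,Y)$ of linearly independent commuting nilpotent elements of $\fg$. In a unipotent subalgebra of dimension at least two, every nonzero element belongs to a commuting pair, because the center is nonzero. Given $(U,Y)$, choose $H,V\in\fg$ with
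\begin{equation}\label{eq:triple}
[H,U]=2U,\qquad [H,V]=-2V,\qquad [U,V]=H,
\end{equation}
and let $\fg_j$ be the $j$-eigenspace of $\ad H$. Then $Y=\sum_{j\geq m}Y_j$ with $Y_j\in\fg_j$, $[U,Y_j]=0$, $m\geq0$ and $Y_m\neq0$. After subtracting a multiple of $U$ from $Y$, we may and do assume that $Y_m\notin\RR U$. The element $Y_m=\lim_{t\to\infty}e^{mt}\Ad(\exp(-tH))Y$ is nilpotent. Let
\[
\fl=\text{the Lie algebra generated by }U,\ V,\ Y_m,
\]
and let $L$ be the corresponding connected subgroup.

\subsection{Statement of the results}
Our main result holds for every $G$.

\begin{theorem}\label{th:main}
Let $\fb\subset\fg$ be any subalgebra containing a commuting pair $(U,Y)$.
\begin{enumerate}
\item If $\kappa_\pi(U)>2$, then $H^1(\fb,\cH^\infty)=0$.
\item Suppose $\kappa_\pi(U)>1$ and $H^1(\fb,\cH^\infty)\neq0$. Then $\pi|_L$ has an irreducible subrepresentation $\sigma$ with $H^1(\fl,\sigma^\infty\otimes F^*)\neq0$ for some finite dimensional $\fl$-module $F$. Moreover, either
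\begin{itemize}
\item[(a)] $\fl\cong\mathfrak{so}(3,1)$ and $m=2$; or
\item[(b)] $\fl\cong\mathfrak{su}(2,1)$, and $\kappa_\pi(Z)\leq1$ for $Z\neq0$ in the highest restricted root space of $\fl$.
\end{itemize}
\end{enumerate}
\end{theorem}

For simple groups of higher rank, the decay hypothesis can be replaced by an algebraic one. Call a nonzero nilpotent element \emph{minimal} if it is conjugate into the root space of the highest restricted root. The next two theorems apply to $L^2_0(G/\Gamma)$ for every lattice $\Gamma$.

\begin{theorem}\label{th:simple}
Let $G$ be simple of real rank at least two, and suppose $\pi$ has no nonzero invariant vectors. Let $\fa$ be the plane spanned by a commuting pair, and let $\fb$ be a subalgebra containing $\fa$. Then $H^1(\fb,\cH^\infty)=0$, except possibly when $(\ad X)^5=0$ for all $X\in\fa$ and, in addition, one of the following holds:
\begin{enumerate}
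\item all nonzero elements of $\fa$ are minimal;
\item $\fa$ contains a minimal element and lies in a copy of $\mathfrak{su}(2,1)$;
\item some limit of conjugates of $\fa$ is a maximal unipotent subalgebra of a copy of $\mathfrak{so}(3,1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:none}
Let $G$ be split of type $E_6$, $E_7$ or $E_8$, or a complex simple group of rank at least two which is not locally isomorphic to a symplectic group. If $\pi$ has no nonzero invariant vectors, then $H^1(\fn,\cH^\infty)=0$ for every unipotent subalgebra $\fn$ of dimension at least two.
\end{theorem}

For $SL(n,\RR)$ we obtain a necessary and sufficient condition. Let $\fu_{i,j}$ denote the elementary matrices. Call a unipotent subalgebra of $\mathfrak{sl}(n,\RR)$ \emph{exceptional} if it is $GL(n,\RR)$-conjugate to one of the following:
\begin{itemize}
\item[(I)] a space of matrices of rank at most one;
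\item[(II)] the span of $\fu_{1,i}+\fu_{i,n}$, $2\leq i\leq k+1$, where $2\leq k\leq n-2$; this is a maximal unipotent subalgebra of the standard $\mathfrak{so}(k+1,1)$;
\item[(III)] for $n=4$ only, a maximal unipotent subalgebra of $\mathfrak{sl}(2,\CC)$ acting on $\CC^2=\RR^4$.
\end{itemize}

\begin{theorem}\label{th:sln}
Let $n\geq3$, and let $\fn\subset\mathfrak{sl}(n,\RR)$ be a unipotent subalgebra of dimension at least two. The following are equivalent:
\begin{enumerate}
\item $H^1(\fn,\cH^\infty)=0$ for every unitary representation of $SL(n,\RR)$ without nonzero invariant vectors;
\item $\fn$ is cocycle rigid on $SL(n,\RR)/SL(n,\ZZ)$;
\item $\fn$ is not exceptional.
\end{enumerate}
In particular, if $\fn$ contains a matrix of rank at least three, then it is cocycle rigid on $SL(n,\RR)/\Gamma$ for every lattice $\Gamma$.
\end{theorem}

Family (I) is the one found by Wang \cite{W1}; for its realization on $SL(3,\RR)/SL(3,\ZZ)$ see Ravotti and Wei \cite{RW}. We will see that $\kappa_\pi(U)\geq\rank U$ for the representations in Theorem \ref{th:sln}. So families (II) and (I) show that the two strict inequalities in Theorem \ref{th:main} cannot be weakened.

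For the exceptional subalgebras the answer depends on the lattice.

\begin{theorem}\label{th:division}
Let $D$ be a central division algebra over $\mathbb{Q}$ of prime degree $n\geq3$, and let $\Gamma\subset SL(n,\RR)$ be a congruence subgroup of the group of elements of reduced norm one in an order of $D$. Then every unipotent subalgebra of dimension at least two is cocycle rigid on the compact space $SL(n,\RR)/\Gamma$.
\end{theorem}

\begin{remark}
For $n=3$, Theorem \ref{th:sln} shows that the pair $(U,U^2)$ with $U$ regular is cocycle rigid on every quotient. Theorem \ref{th:division} shows that the first row action is cocycle rigid on some quotients. By \cite{RW}, all its smooth time changes on these quotients are then smoothly conjugate to linear ones. Consequently the failure of rigidity for every lattice, stated in \cite[Theorem 2.5]{W1} on the basis of an announced result about automorphic spectra, does not hold in that generality. The counterexamples in individual representations given there are not affected.

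We do not claim tame estimates. Nor do we decide, for a general simple group, which of the planes listed in Theorem \ref{th:simple} really fail to be rigid.
\end{remark}

Section \ref{sec:prelim} collects the tools from representation theory. The counterexamples are constructed in Section \ref{sec:examples}. Section \ref{sec:cob} studies the cohomological equation of one unipotent flow. Theorem \ref{th:main} is proved in Section \ref{sec:main}, and the other theorems are deduced from it in the last three sections.

\section{Preliminaries on unitary representation theory}\label{sec:prelim}
\subsection{Sobolev spaces and subelliptic regularity}
Fix a basis $\{X_j\}$ of $\fg$ and put $\Lambda=(1-\sum X_j^2)^{1/2}$. For $s\in\RR$ let $\cH^s$ be the Sobolev space with norm $\norm{v}_s=\norm{\Lambda^sv}$. We write $\norm{\cdot}_{S,s}$ for the norms attached to a subgroup $S$. Derivatives are taken in the sense of distributions. By interpolation, each $X\in\fg$ is bounded from $\cH^s$ to $\cH^{s-1}$, and the norm of $\pi(x)$ on $\cH^s$ is bounded by a constant times a power of $\norm{\Ad x}$. In particular
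\begin{equation}\label{eq:onemore}
\norm{v}_{s+1}=\norm{\Lambda^2v}_{s-1}\leq C_s\Big(\norm{v}_s+\sum\nolimits_j\norm{X_jv}_s\Big).
\end{equation}

The following is a form of the subelliptic theorem of Katok and Spatzier \cite{KS2}. We need it for arbitrary unitary representations, so we include a proof.

\begin{lemma}\label{le:sub}
Suppose the brackets of length at most $r$ of $Z_1,\dots,Z_l$ span $\fg$. Let $M\geq2$. If $Z_i^jv\in\cH$ for all $i$ and all $0\leq j\leq M$, then $v\in\cH^s$ for all $s<M/r$.
\end{lemma}
\begin{proof}
Dyadic decomposition of the spectrum of $\Lambda$ gives the following fact.

$(*)$ Let $s_0<s_1$, $a\geq0$, $b>0$. Suppose that for each small $\epsilon>0$ a vector $u$ is the sum of a vector which is $O(\epsilon^{-a})$ in $\cH^{s_1}$ and a vector which is $O(\epsilon^b)$ in $\cH^{s_0}$. Then $u\in\cH^s$ for all $s<s_0+(s_1-s_0)b/(a+b)$.

Suppose first that $v\in\cH^s$ with $s>0$. By Taylor's formula there are constants $c_j$ such that
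\[
Z_iv=\epsilon^{-1}\sum_{j=0}^{M-1}c_j\,\pi(\exp j\epsilon Z_i)v+O(\epsilon^{M-1})\quad\text{in }\cH .
\]
By $(*)$, $Z_iv\in\cH^{s'}$ for all $s'<s(1-1/M)$.

Suppose next that $v$ and all $Z_iv$ lie in $\cH^{s'}$. Each $x$ in the ball of radius $\epsilon$ about $e$ is a product of a bounded number of elements $\exp tZ_i$ with $\abs{t}\leq C\epsilon^{1/r}$. Hence $\norm{\pi(x)v-v}_{s'}=O(\epsilon^{1/r})$. Let $\eta_\epsilon$ be a standard mollifier supported in this ball. Then $\norm{v-\pi(\eta_\epsilon)v}_{s'}=O(\epsilon^{1/r})$. The first invariant derivatives of $\eta_\epsilon$ have integral zero and $L^1$ norm $O(\epsilon^{-1})$. So \eqref{eq:onemore} gives $\norm{\pi(\eta_\epsilon)v}_{s'+1}=O(\epsilon^{1/r-1})$. By $(*)$, $v\in\cH^{s''}$ for all $s''<s'+1/r$.

Therefore $s_*=\sup\{s:v\in\cH^s\}$ satisfies $s_*\geq1/r$ and $s_*\geq s_*(1-1/M)+1/r$. This gives $s_*\geq M/r$.
\end{proof}

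\subsection{Decay of matrix coefficients}\label{sec:decay}
We use the Howe--Moore theorem \cite{HM} freely, as well as the following known facts. In (A) and (B), $K$ is a maximal compact subgroup and $\Xi$ is the Harish-Chandra function.
\begin{itemize}
\item[(A)] If the matrix coefficients of a dense subspace are in $L^2$, then the representation embeds in a multiple of the regular representation. If they are in $L^{2k+\epsilon}$ for all $\epsilon>0$, with $k$ an integer, then
$\abs{\langle\pi(x)v,w\rangle}\leq(\dim\langle Kv\rangle\dim\langle Kw\rangle)^{1/2}\,\Xi(x)^{1/k}$
for all $K$-finite unit vectors \cite{CHH}.
\item[(B)] For a simple group of real rank one, if the matrix coefficients of a dense subspace are in $L^p$, $p\geq2$, then all $K$-finite matrix coefficients are $O(\Xi^{2/p-\epsilon})$ for every $\epsilon>0$ \cite{Sh,Co}.
\end{itemize}
Bounds such as the one in (A) give bounds in Sobolev norms by summation over $K$-types, see \cite{KS1}.

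Let $G$ be simple and noncompact. Fix a split Cartan subspace $\ft$ and a positive chamber, and let $\theta$ be the highest restricted root. For nilpotent $U\neq0$, let $H_U$ be the conjugate of $H$ in the closed positive chamber. We say that a nonzero rational combination $\chi$ of roots is a \emph{decay weight} for $\pi$ if for every $\epsilon>0$ there are $C$ and $s$ with
\[
\abs{\langle\pi(\exp X)v,w\rangle}\leq Ce^{-\chi(X)+\epsilon\abs{X}}\norm{v}_s\norm{w}_s,\qquad X\in\ft .
\]
\begin{itemize}
\item[(C)] (Oh \cite{Oh}) Let $G$ have real rank at least two, and suppose $\pi$ has no nonzero invariant vectors. If $\Sigma$ is a nonempty strongly orthogonal set of non-multipliable restricted roots, then $\frac12\sum_{\alpha\in\Sigma}\alpha$ is a decay weight. If $G$ is complex and not symplectic, then $\sum_{\alpha\in\Sigma}\alpha$ is a decay weight.
\end{itemize}

\begin{lemma}\label{le:weight}
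Let $\chi$ be a decay weight and $\chi^+$ its dominant Weyl conjugate. Then $\kappa_\pi(U)\geq\chi^+(H_U)\geq\chi(H_U)$. If $G$ is split or complex, then also $\chi^+(H_U)\geq\chi^+(\theta^\vee)$.
\end{lemma}
\begin{proof}
The group $K$ acts boundedly on $\cH^s$, so $\chi^+$ is a decay weight. Some multiple $l\chi^+$ is the highest restricted weight of a finite dimensional representation $\tau$. On the positive chamber we have $\norm{\tau(\exp X)}\asymp e^{l\chi^+(X)}$ and $\chi^+(X)\asymp\abs{X}$. So \eqref{eq:decay} holds for all $\delta<1/l$, and $d_\tau(U)=l\chi^+(H_U)$. In the split or complex case, $H_U$ is a nonzero dominant element of the coroot lattice. Hence $H_U-\theta^\vee$ is a sum of positive coroots.
\end{proof}

We also need the absence of invariant distributions of very small order. Put $\cH^{0-}=\bigcap_{\epsilon>0}\cH^{-\epsilon}$.

\begin{lemma}\label{le:inj}
Let $G$ be semisimple and suppose \eqref{eq:decay} holds for some $(\tau,\delta)$. Let $X,X'$ be commuting nonzero nilpotent elements, and let $D=X'^ku+u'$ with $u,u'\in\cH^{0-}$. If $X^kD=0$, then $D=0$.
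\end{lemma}
\begin{proof}
Convolve $D$ with a test function on the abelian group $\exp(\RR X+\RR X')$. The result is killed by $X^k$, and all its $X$-derivatives lie in $\cH^{0-}$. So it suffices to show that $X$ is injective on $\cH^{0-}$.

For $w\in\cH^\infty$ put $w_T=\frac1T\int_0^T\pi(\exp tX)w\,dt$. By \eqref{eq:decay}, $\norm{w_T}=O(T^{-c})$ for some $c>0$, while $\norm{w_T}_1$ grows at most polynomially. By interpolation, $\norm{w_T}_\epsilon\to0$ for small $\epsilon>0$. If $v\in\cH^{0-}$ and $Xv=0$, then $\langle v,w\rangle=\langle v,w_T\rangle\to0$.
\end{proof}

\subsection{Two lemmas for the rank one subgroups}
\begin{lemma}\label{le:mackey}
If a unitary representation of $SL(2,\CC)\ltimes\CC^2$ has no nonzero $\CC^2$-invariant vectors, then its restriction to $SL(2,\CC)$ has no irreducible subrepresentation.
\end{lemma}
\begin{proof}
The group $SL(2,\CC)$ is transitive on the nontrivial characters of $\CC^2$, with stabilizer a maximal unipotent subgroup $N$. By Mackey's theorem the restriction is induced from $N$. So it is a direct integral of representations $\Ind_N^{SL(2,\CC)}\psi$, $\psi\in\widehat N$, and it suffices to show that none of these has an irreducible subrepresentation.

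Those with $\psi\neq1$ are mutually equivalent, by conjugation with diagonal matrices. Their integral against Haar measure on $\widehat N$ is the regular representation, and $SL(2,\CC)$ has no discrete series. This settles the case $\psi\neq1$. For $\psi=1$ we get the integral of the unitary principal series against Haar measure on the dual of $\CC^\times$, in which every equivalence class has measure zero.
\end{proof}

\begin{lemma}\label{le:smoothing}
Let $R$ be a continuous representation of a simply connected Lie group, with Lie algebra $\fl$, on a Hilbert space $\mathcal E$. Suppose $H^1(\fl,\mathcal E^\infty)=0$. Then every cocycle $c$ of $\fl$ with values in the $C^1$ vectors has the form $c(X)=X\psi$ for a $C^1$ vector $\psi$.
\end{lemma}
\begin{proof}
The $\mathcal E$-valued $1$-form whose value on the left invariant field $X$ at $x$ is $R(x)c(X)$ is closed. Its primitive $b$ with $b(e)=0$ satisfies $b(xy)=b(x)+R(x)b(y)$. Let $\eta$ be a test function of integral one and put $b_0=\int\eta(y)b(y)\,dy$. Then
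\[
b(x)+R(x)b_0=\int\eta(x^{-1}y)b(y)\,dy
\]
is smooth in $x$. Hence $b_0$ is a $C^1$ vector, and the cocycle $c(X)+Xb_0$ has values in $\mathcal E^\infty$. By assumption it is a coboundary.
\end{proof}

\subsection{Formal solutions}\label{sec:formal}
Let $U$ be nilpotent and injective on $\cH$. Since $\ad U$ is locally nilpotent on the enveloping algebra $\mathcal U(\fg)$, the powers of $U$ form an Ore set. In particular
\begin{equation}\label{eq:ore}
\text{for all }P\in\mathcal U(\fg)\text{ and }k\geq0\text{ there is }k'\text{ with }U^{k'}P\in\mathcal U(\fg)U^k .
\end{equation}
So we can form the localization
\[
\cW=\cH^\infty[U^{-1}]=\{U^{-k}g:\ k\geq0,\ g\in\cH^\infty\}.
\]
It is a $\fg$-module which contains $\cH^\infty$ and on which $U$ is bijective. Such localizations are a standard algebraic tool, see \cite[Section 4]{Ma}.

For $\varphi=U^{-k}g\in\cW$ we write $\varphi\in\cH$ if $U^k\varphi_0=g$ for some $\varphi_0\in\cH$. By the spectral theorem $\varphi_0$ is unique and depends only on $\varphi$, and we identify the two. If moreover the distributional derivative $X\varphi_0$ lies in $\cH$, then by \eqref{eq:ore} it is the vector identified with $X\varphi\in\cW$. For an integer $N\geq0$ put
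\[
\cW^N=\{\varphi\in\cW:\ \varphi\in\cH\text{ and }\varphi_0\in\cH^N\}.
\]
Then $\fg\,\cW^{N+1}\subset\cW^N$ and $\bigcap_N\cW^N=\cH^\infty$.

\section{Explicit counterexamples in $SL(n,\RR)$}\label{sec:examples}
\begin{proposition}\label{pr:examples}
If $n\geq3$ and $\fn\neq0$ is exceptional, then $\fn$ is not cocycle rigid on $SL(n,\RR)/SL(n,\ZZ)$.
\end{proposition}
\begin{proof}
Let $\mathcal C\subset\wedge^2\RR^4$ be the cone of nonzero decomposable bivectors. The spaces of even functions $L^2_{\rm ev}(\RR^n)$ and $L^2_{\rm ev}(\mathcal C)$ both have the form $\int_\RR\Ind_P^G(\abs{\det}^{it})\,dt$. Here $P$ is the stabilizer of a line or of a plane, and $\det$ is the determinant on that subspace. By Langlands' decomposition \cite{La}, applied to the Eisenstein series of the constant function on the Levi factor, the first space embeds in $L_0^2(SL(n,\RR)/SL(n,\ZZ))$. The second embeds in the sum of two copies of $L_0^2(SL(4,\RR)/SL(4,\ZZ))$, one for each sign of $t$.

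So it suffices to find a nontrivial cocycle in one of these two spaces. In each of them, even test functions are smooth vectors, and smooth vectors are smooth functions away from the origin. We may modify $\fn$ by $GL(n,\RR)$-conjugation and by $X\mapsto-X^{t}$, since these operations preserve the equivalence class of $L_0^2(SL(n,\RR)/SL(n,\ZZ))$. In each case we construct an even function $f$ whose derivatives $\omega(X)=Xf$, $X\in\fn$, are test functions. These derivatives form a cocycle.

\smallskip
\noindent\textbf{Case (I).} This is the example of \cite{W1} in another model. A linear space of matrices of rank at most one has a common kernel or a common image. So we may assume that $\fn$ consists of vector fields $x_1\partial_v$ with $v_1=0$. Let $\psi\in C_c^\infty(\RR^n\setminus0)$ be odd and not identically zero on $\{x_1=0\}$. Put $f=\psi/x_1$, so that $x_1\partial_vf=\partial_v\psi$. Suppose $f'\in L^2$ has the same derivatives. Then $(f-f')1_{\abs{x_1}>\epsilon}$ is an $\fn$-invariant $L^2$ function, so it vanishes by Howe--Moore. Thus $f=f'\in L^2$, which is false.

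\smallskip
\noindent\textbf{Case (II).} Write $x=(x_1,y,z,x_n)$ with $y\in\RR^k$ and $z\in\RR^{n-k-2}$. The algebra $\fn$ is spanned by the fields $x_i\partial_1+x_n\partial_i$, $2\leq i\leq k+1$. They annihilate $x_n$, $z$ and
\[
Q=\abs{y}^2-2x_1x_n=\abs{y}^2+\tfrac12(x_1-x_n)^2-\tfrac12(x_1+x_n)^2 .
\]
Let $\zeta$ be a smooth odd function on $\RR$, equal to $1$ on $[1,\infty)$. Let $\psi\neq0$ be a test function on $(0,\infty)\times\RR^{n-k-2}$ which is even in the second variable. Put
\[
f(x)=\psi(Q,z)\big(x_n\,\zeta(x_1+x_n)-\abs{x_n}\big).
\]
Its derivatives along our fields are $\psi(Q,z)\,x_nx_i\,\zeta'(x_1+x_n)$, and these lie in $C_c^\infty(\RR^n\setminus0)$.

We check that $f\in L^2$. If $x_n>0$ and $f(x)\neq0$, then $x_1+x_n<1$, so $\abs{y}^2\leq Q+2x_n-2x_n^2$. As $f$ is even, $Q,y,z,x_n$ are bounded on its support. In these coordinates Lebesgue measure is $dQ\,dy\,dz\,dx_n/(2\abs{x_n})$, and $\abs{f}\leq C\abs{x_n}$. So $f\in L^2$.

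By Howe--Moore, $f$ is the only $L^2$ primitive of $\omega$. It is not smooth across $\{x_n=0\}$, so $\omega$ is not a coboundary.

\smallskip
\noindent\textbf{Case (III).} As a representation of $SL(2,\CC)$, we have $\wedge^2\RR^4=\RR^{3,1}\oplus\RR^2$, with trivial action on the second summand. In suitable coordinates
\[
\mathcal C=\{(x,x')\neq0:\ Q(x)=\abs{x'}^2\},
\]
and $\fn$ acts on $x\in\RR^4$ as in Case (II) with $k=2$, $n=4$. The part $\{Q>0\}$ of $\mathcal C$ is the product of $\{x:Q(x)>0\}$ with a circle, and the invariant measure is the product of the Lebesgue measures. So the function $f(x)$ of Case (II), viewed as a function on $\mathcal C$, has the same properties as before.
\end{proof}

The function in Case (II) is a smoothed and weighted form of the classical cocycle of $SO(k+1,1)$ on the space of half-spaces of hyperbolic space \cite{Ro}.

\section{Coboundary for unipotent flows}\label{sec:cob}
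\subsection{Coboundary for the horocycle flow of $S=SL(2,\RR)$}
In this part $(\pi,\cH)$ is a tempered representation of $S$, and $U,H,V$ satisfy \eqref{eq:triple}. We put the results of Flaminio and Forni \cite{FF} in the form that we need, with short proofs.

Let $a_t=\pi(\exp tH)$, and let $E(\cdot)$ be the spectral measure of $-iU$. Then $E(\{0\})=0$ and $E(I)a_t=a_tE(e^{2t}I)$. The Casimir operator
\[
\Omega=(H+1)^2+4VU=(H-1)^2+4UV
\]
is self-adjoint and commutes with $\pi(S)$. We have an orthogonal decomposition
\begin{equation}\label{eq:dec}
\cH=\cH_c\oplus\bigoplus_{\mu=0}^\infty\cH_{[\mu]},
\end{equation}
where $\Omega\leq0$ on $\cH_c$ and $\Omega=(\mu+1)^2$ on $\cH_{[\mu]}$. The space $\cH_{[\mu]}$ is a sum of holomorphic and antiholomorphic discrete series of weight $\mu+2$. In the standard Kirillov model it is $L^2(\RR,d\xi/\abs{\xi})$, with values in one multiplicity space for $\xi>0$ and in another for $\xi<0$, and
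\begin{equation}\label{eq:model}
U=i\xi,\qquad H=2\xi\partial_\xi,\qquad V=(4i\xi)^{-1}\big((\mu+1)^2-(H-1)^2\big).
\end{equation}
The smooth vectors are the functions $\abs{\xi}^{\mu/2+1}\gamma(\xi)$ with $\gamma$ Schwartz on each closed half-line, and their topology is the Schwartz topology. For $g\in\cH^\infty$ put
\[
\mathcal D_\mu(g)=(\gamma(0+),\gamma(0-)),
\]
where $\gamma$ corresponds to the component of $g$ in $\cH_{[\mu]}$.

\begin{lemma}\label{le:apriori}
For each $k$ there are $C$ and $s$, independent of $\pi$, such that $\norm{\varphi}\leq C\norm{U^k\varphi}_{S,s}$ whenever $\varphi\in\cH$ and $U^k\varphi\in\cH^\infty$.
\end{lemma}
\begin{proof}
We have $4^kV^kU^k=\prod_{j=0}^{k-1}\big(\Omega-(H+2j+1)^2\big)$. On the joint spectrum, $H$ is purely imaginary and $\Omega=\nu^2$, where $\nu$ is purely imaginary or a positive integer. The $j$-th factor equals $(\nu-2j-1-H)(\nu+2j+1+H)$. Its modulus is at least $1$ unless $\nu=2j+1$. Thus $\norm{\varphi}\leq4^k\norm{V^kU^k\varphi}$ on the orthogonal complement of the spaces $\cH_{[2j]}$, $j<k$.

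In $\cH_{[2j]}$ we have $\varphi=(i\xi)^{-k}\abs{\xi}^{j+1}\gamma$. As $\varphi$ is square integrable, $\gamma=O(\abs{\xi}^{k-j})$ at $0$. Taylor's formula then bounds $\norm{\varphi}$ by a Schwartz seminorm of $\gamma$.
\end{proof}

\begin{lemma}\label{le:principal}
If $g\in\cH_c^\infty$ and $\norm{E([-\epsilon,\epsilon])g}^2=o(\epsilon)$ as $\epsilon\to0$, then $g\in U\cH_c^\infty$.
\end{lemma}
\begin{proof}
Since $\Omega\leq0$, the operator $\sinh(t\sqrt\Omega)/\sqrt\Omega$ has norm at most $t$. Put
\[
f=-4\int_0^\infty e^{-t}\,\frac{\sinh(t\sqrt\Omega)}{\sqrt\Omega}\,a_{-t}Vg\,dt .
\]
Then $(\Omega-(H+1)^2)f=4Vg$. As $Va_{-t}=e^{-2t}a_{-t}V$, all the vectors $V^jf$ and $H^jf$ lie in $\cH$. By Lemma \ref{le:sub} it remains to prove that $Uf=g$.

Let $I\subset\RR\setminus0$ be compact, and let $\Pi$ be the spectral projection of $\Omega$ for a bounded interval. The operator $E(I)U$ is bounded. Put
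\[
w(t)=\Pi E(I)\big(e^{t}Ua_tf-e^{-t}a_tg\big).
\]
Using $a_tU=e^{2t}Ua_t$ we find
\[
w''-\Omega w=\Pi E(I)\big(-4e^tUa_tVg+4e^{-t}a_tUVg\big)=0 .
\]
As $t\to-\infty$ we have $\norm{w(t)}\leq Ce^t+e^{-t}\norm{E(e^{2t}I)g}\to0$. Since $\Omega\Pi$ is bounded, $w''\to0$, and hence $w'\to0$. The energy $\norm{w'}^2-\langle\Omega w,w\rangle$ is constant, so it vanishes. Both of its terms are nonnegative, so $w'=0$ and $w=0$. Take $t=0$ and let $I$ and $\Pi$ increase. This gives $Uf=g$.
\end{proof}

In the next lemma $f=U^{-1}g$ is the formal solution of Section \ref{sec:formal}, for the group $S$.

\begin{lemma}\label{le:discrete}
Let $g\in\cH^\infty$ and $f=U^{-1}g$.
\begin{enumerate}
\item Let $g\in\cH_{[\mu]}$. Then $(H-\mu)f$ and $V^{\mu+1}f$ are smooth vectors. If $\mathcal D_\mu(g)=0$, then $f$ is smooth. If $\mathcal D_\mu(g)\neq0$, then $V^\mu f\notin\cH$.
\item If $g\in\bigoplus_{\mu>2M}\cH_{[\mu]}$, then $f\in\cH$, and its distributional derivatives $V^jf$, $j\leq M$, lie in $\cH$.
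\end{enumerate}
\end{lemma}
\begin{proof}
(1) Formal solutions are functions on $\RR\setminus0$, on which the Lie algebra acts by \eqref{eq:model}. Modulo smooth vectors, $f$ equals $\mp i\gamma(0\pm)\abs{\xi}^{\mu/2}$ times a cutoff function equal to $1$ near $0$. All the assertions follow from
\[
V\abs{\xi}^{\mu/2-j}=(j+1)(\mu-j)\,(i\xi)^{-1}\abs{\xi}^{\mu/2-j}.
\]

(2) First let $g\in\cH_{[\mu]}$ with $\mu>2M$. The function $V^jf$ is $\abs{\xi}^{\mu/2-j}$ times a Schwartz function, so it lies in $\cH$ for $j\leq M$. Cutting off $f$ smoothly on $\abs{\xi}\leq\epsilon$ produces smooth vectors $f_\epsilon$ with $V^jf_\epsilon\to V^jf$ in $\cH$. So these functions are the distributional derivatives of $f$. They satisfy
\[
(\mu-2j-H)(\mu+2j+2+H)V^jf=4V^{j+1}g .
\]
Hence $\norm{V^jf}\leq4\norm{V^{j+1}g}$, and we can sum over $\mu$.
\end{proof}

\subsection{Coboundary for unipotent flows in $G$}
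We return to $G$. Since $G$ is linear, the triple \eqref{eq:triple} defines a homomorphism from $S=SL(2,\RR)$ to $G$. We write $\pi|_S$ for the pull-back of $\pi$. The proof of (1) below is the centralizer trick of \cite{W1}, which is attributed there to Flaminio.

\begin{proposition}\label{pr:reg}
Suppose $\pi|_S$ is tempered.
\begin{enumerate}
\item If $\varphi\in\cW^0$ and $[Z,U]\in\RR U$, then all distributional derivatives $Z^j\varphi$ lie in $\cH$. Moreover $H\cW^N\subset\cW^N$ for every $N$.
\item For each $N$ there is $M$ with the following property. If $\varphi\in\cW^0$ and its distributional derivatives $V^j\varphi$, $j\leq M$, lie in $\cH$, then $\varphi\in\cW^N$.
\item The subspace $U\cH^\infty$ is closed in $\cH^\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $U^k\varphi=g\in\cH^\infty$ and $[Z,U]=cU$. Then
\[
U^k\pi(\exp tZ)\varphi=e^{-kct}\pi(\exp tZ)g
\]
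is a smooth curve in $\cH^\infty$. By Lemma \ref{le:apriori}, the difference quotients of $\pi(\exp tZ)\varphi$ at $t=0$ are Cauchy in $\cH$. So $Z\varphi\in\cH$. It lies in $\cW^0$, and we can iterate. If $\varphi\in\cW^N$ and $P\in\mathcal U(\fg)$ has order at most $N$, then $P\varphi\in\cW^0$. Hence $PH\varphi=HP\varphi-[H,P]\varphi\in\cH$.

(2) By the representation theory of $\mathfrak{sl}(2,\RR)$, $V$ and the centralizer of $U$ generate $\fg$. Apply (1) and Lemma \ref{le:sub}.

(3) Suppose $f_i\in\cH^\infty$ and $Uf_i$ converges in $\cH^\infty$. Let $P\in\mathcal U(\fg)$. By \eqref{eq:ore}, $U^kPf_i$ converges in $\cH^\infty$ for some $k$. By Lemma \ref{le:apriori}, $Pf_i$ converges in $\cH$. So $f_i$ converges in $\cH^\infty$.
\end{proof}

\begin{lemma}\label{le:reduce}
Suppose $U\in\fb$ is nilpotent and injective on $\cH$. A cocycle $\omega$ of $\fb$ with $\omega(U)\in U\cH^\infty$ is a coboundary.
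\end{lemma}
\begin{proof}
Subtracting a coboundary, we may assume $\omega(U)=0$. Then $U\omega(X)=\omega([U,X])$ for $X\in\fb$. So $U^k\omega(X)=0$ for large $k$, and $\omega(X)=0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}
Assume that $\kappa_\pi(U)>1$ and that $\omega$ is a cocycle of $\fb$ which is not a coboundary. We will prove the conclusions of part (2), and also that $\kappa_\pi(U)\leq2$. The latter gives part (1).

Fix $(\tau,\delta)$ and $s$ as in \eqref{eq:decay} with $\delta d>1$, where $d=d_\tau(U)$. We have $\norm{\tau(\exp tH)}\geq e^{d\abs{t}}$, and the radial density of Haar measure on $S$ is $O(e^{2t})$. So smooth matrix coefficients are in $L^2(S)$, and $\pi|_S$ is tempered. Put
\[
g=\omega(U),\qquad h=\omega(Y),\qquad f=U^{-1}g\in\cW .
\]
Then $Yg=Uh$, so $Uf=g$ and $Yf=h$. By Lemma \ref{le:reduce}, $f\notin\cH^\infty$.

\subsection{The higher rank trick}
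\begin{lemma}\label{le:trick}
We have $\norm{E([-\epsilon,\epsilon])g}^2=o(\epsilon)$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
Consider
\[
B(r)=\int_\RR\langle\pi(\exp(tU+rY))g,g\rangle\,dt .
\]
The matrix $\tau(\exp(tU+rY))$ is a polynomial of degree $d$ in $t$. Its leading coefficient $\tau(U)^d\tau(\exp rY)/d!$ is a nowhere vanishing polynomial in $r$, so its norm is bounded below. For each $r$, factor a matrix entry whose leading coefficient is largest. We get real numbers $t_1,\dots,t_d$ with
\[
\norm{\tau(\exp(tU+rY))}\geq c\min_i\abs{t-t_i}^d ,
\]
where $c>0$ is independent of $r$. The logarithm is a polynomial on unipotent matrices, and $\tau(U)$, $\tau(Y)$ are linearly independent. So $b(r)=\inf_t\norm{\tau(\exp(tU+rY))}\geq1$ tends to infinity with $r$. Since $\delta d>1$, the integral defining $B(r)$ converges absolutely, and
\[
\abs{B(r)}\leq C\int_\RR\max\big(b(r),c\abs{t}^d\big)^{-\delta}dt\longrightarrow0\qquad(r\to\infty).
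\]

On the other hand, $\pi(\exp rY)g-g=Uv$, where $v=\int_0^r\pi(\exp r'Y)h\,dr'$ is smooth. Hence $B(r)-B(0)=\int_\RR\frac{d}{dt}\langle\pi(\exp tU)v,g\rangle\,dt=0$. Therefore $B(0)=0$. The spectral measure of $g$ has an integrable Fourier transform, so it has a continuous density. The value of this density at $0$ is $B(0)/2\pi=0$.
\end{proof}

\subsection{Weight components of the formal solution}
The space $\cW$ is contained in the corresponding space for $S$, and there we can decompose $f$ according to \eqref{eq:dec}. For every $n$,
\begin{equation}\label{eq:split}
f=f_c+f_{[0]}+\dots+f_{[n]}+f_{>n}.
\end{equation}
By Lemmas \ref{le:trick} and \ref{le:principal}, $f_c$ is $S$-smooth. For any polynomial $q$ we have $q(H)f_{>n}=U^{-1}q(H-2)g_{>n}$. By Lemma \ref{le:discrete}(2), this element lies in $\cH$ together with its $V$-derivatives of order at most $n/2$.

If $\mathcal D_\mu(g)=0$ for all $\mu$, then every $f_{[\mu]}$ is $S$-smooth. So all $V$-derivatives of $f$ lie in $\cH$, and $f\in\cH^\infty$ by Proposition \ref{pr:reg}(2). This is false. Hence we can define
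\[
\lambda=\min\{\mu\geq0:\ \mathcal D_\mu(g)\neq0\}.
\]

The terms of \eqref{eq:split} need not lie in $\cW$, because the projections in \eqref{eq:dec} need not preserve $G$-smooth vectors. We therefore separate them by polynomials in $H$. For $0\leq\mu\leq n$ put
\[
p_n(x)=\prod_{j=0}^n(x-j),\qquad e_{\mu,n}(x)=\prod_{0\leq j\leq n,\ j\neq\mu}\frac{x-j}{\mu-j}.
\]
We claim that for each $N$ and all sufficiently large $n$, the elements
\begin{equation}\label{eq:small}
p_n(H)f,\qquad e_{\mu,n}(H)f\quad(\mu<\lambda),\qquad V^{\lambda+1}e_{\lambda,n}(H)f
\end{equation}
lie in $\cW^N$. Indeed, by Lemma \ref{le:discrete}(1), each of these operators sends $f_c$, $f_{[0]},\dots,f_{[n]}$ to $S$-smooth vectors. It sends $f_{>n}$ to a vector whose $V$-derivatives of order at most $n/2-\lambda-1$ lie in $\cH$. So the claim follows from Proposition \ref{pr:reg}(2). On the other hand,
\begin{equation}\label{eq:big}
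V^\lambda e_{\lambda,n}(H)f\notin\cH\qquad(n\geq\lambda),
\end{equation}
because the $[\lambda]$-component of this element differs from $V^\lambda f_{[\lambda]}$ by an $S$-smooth vector.

Now consider the $\fg$-module
\[
\mathcal T=\varprojlim_N\ \cW/\cW^N .
\]
Smooth vectors have image zero in $\mathcal T$. The polynomial $e_{\mu,n+1}-e_{\mu,n}$ is a scalar multiple of $p_n$. So by \eqref{eq:small} the limit $f_\mu=\lim_ne_{\mu,n}(H)f$ exists in $\mathcal T$, and $f_\mu=0$ for $\mu<\lambda$. Also $Hf_\mu=\mu f_\mu$, since $(x-\mu)e_{\mu,n}$ is a scalar multiple of $p_n$.

\begin{lemma}\label{le:top}
In $\mathcal T$ we have $Uf_\lambda=0$, $V^{\lambda+1}f_\lambda=0$, $Y_mf_\lambda=0$ and $V^\lambda f_\lambda\neq0$.
\end{lemma}
\begin{proof}
The first relation holds because $Ue_{\lambda,n}(H)f=e_{\lambda,n}(H-2)g$ is smooth. The assertions about $V$ follow from \eqref{eq:small} and \eqref{eq:big}.

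Fix $N$. Take $n\geq\lambda$ so large that $p_{n'}(H)f\in\cW^{N+1}$ for all $n'\geq n$. Since $\sum_{\mu\leq n}e_{\mu,n}=1$, we have $f=\sum_{\mu=\lambda}^nf_\mu$ in $\cW/\cW^{N+1}$. As $Yf=h$ is smooth,
\[
\sum_{\mu=\lambda}^n\ \sum_{j\geq m}Y_jf_\mu=0\qquad\text{in }\cW/\cW^N .
\]
By Proposition \ref{pr:reg}(1), $H$ acts on $\cW/\cW^N$. The term $Y_jf_\mu$ lies in the eigenspace with eigenvalue $\mu+j$, and $Y_mf_\lambda$ is the only term with $\mu+j=\lambda+m$. So it vanishes in $\cW/\cW^N$, for every $N$.
\end{proof}

\subsection{A finite dimensional module}
The next lemma is a case of a theorem of Fernando and Kac, see \cite{Fe}.

\begin{lemma}\label{le:finite}
The $\fl$-module $F=\mathcal U(\fl)f_\lambda\subset\mathcal T$ is finite dimensional, and $U$, $V$, $Y_m$ act nilpotently on it.
\end{lemma}
\begin{proof}
Each of $U,V,Y_m$ is $\ad$-nilpotent and has a power which kills $f_\lambda$. So each acts locally nilpotently on $F$. If $X$ is one of them, then $e^{tX}$ is defined on $F$ and conjugates the action of $X'\in\fl$ into that of $e^{t\ad X}X'$. Hence the orbits of $U,V,Y_m$ under the group generated by these $e^{t\ad X}$ consist of locally nilpotent operators. The span of these orbits is stable under $\ad U$, $\ad V$ and $\ad Y_m$, so it equals $\fl$. Thus $\fl$ has a basis $Z_1,\dots,Z_l$ of elements acting locally nilpotently. By the Poincar\'e--Birkhoff--Witt theorem $F=\CC[Z_1]\cdots\CC[Z_l]f_\lambda$, which is finite dimensional.
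\end{proof}

\begin{lemma}\label{le:chain}
Suppose $\fl$ is not simple of real rank one. Then there are nonzero elements $V=Z_0,Z_1,\dots,Z_l=U$ of $\fl$, nilpotent in $\fg$ and on $F$, such that $[Z_i,Z_{i+1}]=0$ for all $i$.
\end{lemma}
\begin{proof}
Suppose first that the radical of $\fl$ is nonzero. It acts by scalars on each irreducible subquotient of the $\fl$-modules $F$ and $\fg_\CC$. These scalars vanish, because the generators of $\fl$ act nilpotently and so all of $\fl$ acts with trace zero. Thus the radical acts nilpotently on $F$ and on $\fg$. It contains a nonzero abelian ideal of $\fl$. In this ideal choose nonzero $Z_1$, $Z_2$ with $[V,Z_1]=0$ and $[U,Z_2]=0$. Then $V,Z_1,Z_2,U$ is a chain.

Now suppose that $\fl$ is semisimple. It has no compact factor, since it is generated by nilpotent elements. So its real rank is at least two. Its nilpotent elements are nilpotent in all finite dimensional modules, and each lies in the nilradical of a minimal parabolic subalgebra. Two nonzero elements of one such nilradical are joined through its center. Any two minimal parabolic subalgebras are connected by a gallery in the Tits building. As the rank is at least two, consecutive members of the gallery lie in a common proper parabolic subalgebra. Its nilradical is nonzero and is contained in the nilradicals of both. This gives the chain.
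\end{proof}

Put $k=\dim F$. Then $k\geq\lambda+1$, and $k=1$ if $\lambda=0$. Fix an integer $N\geq2k+\abs{s}+2$. Choose $n$ so large that
\[
\varphi=V^\lambda e_{\lambda,n}(H)f\in\cW
\]
represents $V^\lambda f_\lambda$ modulo $\cW^N$. We record the properties of $\varphi$:
\begin{gather}
\varphi\notin\cH,\qquad U^k\varphi\in\cH^\infty,\qquad (H+\lambda)\varphi\in\cW^N,\label{eq:phi}\\
Z^k\varphi\in\cW^{N-k}\quad\text{if $Z\in\fl$ is nilpotent on $F$}.\notag
\end{gather}
The second one holds because $U^{\lambda+1}V^\lambda\in\mathcal U(\fg)U$.

\subsection{The algebra $\fl$ is simple of real rank one}
Suppose it is not, and take a chain as in Lemma \ref{le:chain}. Put $\psi=(H+\lambda)\varphi\in\cH^N$ and
\[
\varphi^*=\int_0^\infty e^{-\lambda t}a_{-t}\psi\,dt .
\]
If $\lambda>0$, the integral converges in $\cH$. In any case \eqref{eq:decay} shows that $\norm{a_{-t}\psi}_{-s}$ decays exponentially. By interpolation so does $\norm{a_{-t}\psi}_{-\epsilon}$ for each $\epsilon>0$. So $\varphi^*\in\cH^{0-}$.

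We claim that
\begin{equation}\label{eq:transport}
Z_i^k\varphi^*=Z_i^k\varphi,\qquad 0\leq i\leq l .
\end{equation}
Here the left side is a distributional derivative. The right side is computed in $\cW$, and is a vector in $\cH^{N-k}$. For $i=0$ we use $Va_{-t}=e^{-2t}a_{-t}V$ and $V^k\psi=(H+\lambda+2k)V^k\varphi$:
\[
V^k\varphi^*=\int_0^\infty e^{-(\lambda+2k)t}a_{-t}(H+\lambda+2k)V^k\varphi\,dt=V^k\varphi .
\]
Suppose \eqref{eq:transport} holds for $i$, and let $D=Z_{i+1}^k\varphi^*-Z_{i+1}^k\varphi$. Since $Z_i$ and $Z_{i+1}$ commute and $N\geq2k$, we have $Z_i^kD=Z_{i+1}^k(Z_i^k\varphi^*-Z_i^k\varphi)=0$. Lemma \ref{le:inj} gives $D=0$. This proves the claim.

In particular $U^k\varphi^*=U^k\varphi$. To contradict \eqref{eq:phi}, it suffices to show that $\varphi^*\in\cH$. This is already known if $\lambda>0$.

Let $\lambda=0$. Then $k=1$, so $U\varphi^*$ and $V\varphi^*$ lie in $\cH$. Let $P$ be the average of the four operators $\pi(\exp(\pm2U))$ and $\pi(\exp(\pm2V))$. Integrating along the two flows gives $(1-P)\varphi^*\in\cH$. The elements $\exp2U$ and $\exp2V$ generate a discrete free subgroup of $S$, and $\pi|_S$ is tempered. So $\norm{P}<1$ on $\cH$, by Kesten's theorem. By interpolation, $\norm{P}<1$ on $\cH^{-\epsilon}$ for small $\epsilon$. Therefore
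\[
\varphi^*=\sum_{j\geq0}P^j(1-P)\varphi^*\in\cH .
\]
This contradiction shows that $\fl$ is simple of real rank one.

\subsection{The rank one case}
\noindent\textbf{\emph{Identification of $\fl$.}}
The line $\RR H$ is a split Cartan subspace of $\fl$. Choose a Cartan involution $\vartheta$ of $\fl$ with $\vartheta H=-H$. For $X\neq0$ in a restricted root space, $[X,\vartheta X]$ is a nonzero multiple of $H$. In particular $V\in\RR\,\vartheta U$. The centralizer of $H$ in $\fl$ has no nonzero nilpotent elements. So $m>0$, and each of $U$, $Y_m$ lies in a positive root space.

If $m\neq2$, then one of them lies in $\fl_\alpha$ and the other in $\fl_{2\alpha}$. By \cite[Ch.~IX, Theorem 3.1]{He}, they and their images under $\vartheta$ generate a copy of $\mathfrak{su}(2,1)$. So $\fl\cong\mathfrak{su}(2,1)$.

If $m=2$, let $Y'\neq0$ be the component of $Y_2$ orthogonal to $U$, and put $T=[\vartheta U,Y']$. Then $T$ commutes with $H$ and is orthogonal to it. So $T=\vartheta T=[U,\vartheta Y']$. Since $[U,Y']=0$, we get
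\[
[U,T]=[[U,\vartheta U],Y']\in\RR Y',\qquad [Y',T]=[U,[Y',\vartheta Y']]\in\RR U .
\]
These relations and their images under $\vartheta$ show that $U,Y',\vartheta U,\vartheta Y',H,T$ span a subalgebra. Thus $\fl$ is simple with $3<\dim\fl\leq6$, and $\fl\cong\mathfrak{so}(3,1)$.

\smallskip
\noindent\textbf{\emph{The subrepresentation $\sigma$.}}
Put $v_0=V^\lambda f_\lambda$. Choose a linear map $\iota:F\to\cW$ such that $\iota(v)$ represents $v$ modulo $\cW^N$ and $\iota(v_0)=\varphi$. Then
\[
c(X)(v)=X\iota(v)-\iota(Xv)
\]
defines a cocycle of $\fl$ with values in $\cH^{N-1}\otimes F^*$. As $U^kv_0=0$,
\begin{equation}\label{eq:telescope}
U^k\varphi=\sum_{j=0}^{k-1}U^{k-1-j}\big(c(U)(U^jv_0)\big).
\end{equation}
Decompose $\pi|_L=\int\pi_z\,dz$ into irreducible representations. Almost every $\pi_z$ is tempered on $S$, and the Sobolev spaces of $L$ decompose accordingly.

Suppose that $H^1(\fl,\cH_z^\infty\otimes F^*)=0$ for almost every $z$. By Lemma \ref{le:smoothing}, there is $\psi_z:F\to\cH_z$ with $c_z(X)(v)=X\psi_z(v)-\psi_z(Xv)$. The computation leading to \eqref{eq:telescope} applies to $\psi_z$ as well, and gives $U^k\psi_z(v_0)=(U^k\varphi)_z$. By Lemma \ref{le:apriori}, the vectors $\psi_z(v_0)=U^{-k}(U^k\varphi)_z$ form a square integrable field. So $\varphi\in\cH$, contrary to \eqref{eq:phi}.

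Hence $H^1(\fl,\cH_z^\infty\otimes F^*)\neq0$ on a set of positive measure. By Wigner's lemma \cite{BW}, these $\pi_z$ have the infinitesimal character of a constituent of $F$. So they belong to finitely many equivalence classes. One of these classes, $\sigma$, has positive measure, and is therefore a subrepresentation of $\pi|_L$.

\smallskip
\noindent\textbf{\emph{The decay exponent.}}
Let $\fl\cong\mathfrak{so}(3,1)$. The radial density of Haar measure on $L$ at $\exp tH$ is $O(e^{4t})$. If $\kappa_\pi(U)>2$, then smooth matrix coefficients are in $L^2(L)$. By (A), $\sigma$ is then a discrete series representation, and $L$ has none. So $\kappa_\pi(U)\leq2$.

Let $\fl\cong\mathfrak{su}(2,1)$, let $0\neq Z\in\fl_{2\alpha}$, and let $H_Z$ be the coroot of $2\alpha$. The half sum of positive roots satisfies $\rho(H_Z)=2$. Since $\sigma\otimes F^*$ has no invariant vectors, averaging over a maximal compact subgroup identifies $H^1(\fl,\sigma^\infty\otimes F^*)$ with relative Lie algebra cohomology. For tempered representations of $SU(2,1)$ the latter vanishes outside degree $2$ \cite[Ch.~III, \S5]{BW}. So $\sigma$ is a Langlands quotient with parameter $\nu$, $\operatorname{Re}\nu(H_Z)>0$. Its infinitesimal character is integral, so $\nu(H_Z)$ is an integer and $\nu(H_Z)\geq1$. By Langlands' asymptotic formula \cite[Ch.~IV, \S4]{BW}, some $K$-finite matrix coefficient of $\sigma$ has modulus at least $c\,e^{(\nu-\rho)(tH_Z)}\geq c\,e^{-t}$ at $\exp tH_Z$ for large $t$, where $c>0$.

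If $\kappa_\pi(Z)>1$, then smooth matrix coefficients of $\pi$ lie in $L^p(L)$ for some $p<4$. By (B), all $K$-finite coefficients of $\pi|_L$ are then $o(e^{-t})$, a contradiction. So $\kappa_\pi(Z)\leq1$. As $H$ equals $H_Z$ or $2H_Z$, we get $\kappa_\pi(U)\leq2$. This completes the proof of Theorem \ref{th:main}.\qed

\section{Proof of Theorems \ref{th:simple} and \ref{th:none}}
\begin{lemma}\label{le:minimal}
Let $G$ be simple of real rank at least two, and let $U\neq0$ be nilpotent and not minimal. Then $\sum_{\alpha\in\Sigma}\alpha(H_U)>2$ for some strongly orthogonal set $\Sigma$ of non-multipliable roots.
\end{lemma}
\begin{proof}
We always have $\theta(H_U)\geq2$. If the inequality is strict, take $\Sigma=\{\theta\}$. If $\beta(H_U)>0$ for a non-multipliable root $\beta$ orthogonal to $\theta$, take $\Sigma=\{\theta,\beta\}$.

Suppose neither happens. If the root system is not of type $A$, the roots orthogonal to $\theta$ span $\theta^\perp$, so $H_U=\theta^\vee$. In type $A$ we get $H_U=(a,b,\dots,b,c)$. As $H_U$ is conjugate to $-H_U$, again $H_U=\theta^\vee$. The $2$-eigenspace of $\ad\theta^\vee$ is the root space of $\theta$, so $U$ is minimal.
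\end{proof}

\subsection{Proof of Theorem \ref{th:simple}}
Suppose $H^1(\fb,\cH^\infty)\neq0$, and let $0\neq X\in\fa$. By Theorem \ref{th:main}, (C) and Lemma \ref{le:weight}, we have $\frac12\theta(H_X)\leq\kappa_\pi(X)\leq2$. Since $\theta(H_X)=d_{\Ad}(X)$, we get $(\ad X)^5=0$.

If (1) fails, choose a basis $U,Y$ of $\fa$ with $U$ not minimal. By Lemma \ref{le:minimal}, (C) and Lemma \ref{le:weight}, $\kappa_\pi(U)>1$. So Theorem \ref{th:main}(2) applies. In case (a), $\Ad(\exp(-tH))\fa$ converges to the span of $U$ and $Y_2$, which gives (3). In case (b), $\kappa_\pi(Z)\leq1$, so $Z$ is minimal. Hence $U\in\fl_\alpha$, $Y_m\in\fl_{2\alpha}$, $m=4$, and $H$ is conjugate to $2\theta^\vee$. The largest eigenvalue of $\ad H$ is then $4$. So $Y=Y_4\in\fl$, which gives (2).\qed

\subsection{Proof of Theorem \ref{th:none}}
Let $G$ be complex. By (C) and Lemmas \ref{le:weight} and \ref{le:minimal}, $\kappa_\pi(U)\geq2$ for all nilpotent $U\neq0$, and $\kappa_\pi(U)>2$ unless $U$ is minimal. If $H^1(\fn,\cH^\infty)\neq0$, we are therefore in case (a) of Theorem \ref{th:main} with $U$ minimal. Then $\fg_2=\CC U$, so $L$ is the $SL(2,\CC)$ of a long root. Since $G$ is not symplectic, this root lies in a subsystem of type $A_2$. So $L$ lies in a subgroup $SL(2,\CC)\ltimes\CC^2$. By Howe--Moore and Lemma \ref{le:mackey}, $\pi|_L$ has no irreducible subrepresentation, a contradiction.

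Let $G$ be split of type $E$. We show that $\kappa_\pi(U)\geq5/2$ for all nilpotent $U\neq0$, which suffices by Theorem \ref{th:main}(1). We use Howe's method of restriction to a Heisenberg group; see \cite{LZ} for a detailed study of decay in these groups.

The group $G$ contains a split $E_6$ generated by root subgroups. Hence it contains a Heisenberg group of dimension $21$ normalized by a subgroup $M$ which is generated by root subgroups and is locally isomorphic to $SL(6,\RR)$. The symplectic module is $\wedge^3\RR^6$. The center of the Heisenberg group has no invariant vectors. By the Stone--von Neumann theorem, $\pi|_M$ is therefore a sum of two tensor products of unitary representations of a double cover, each with an oscillator representation of $Sp(\wedge^3\RR^6)$ as one factor.

Let $x=\diag(x_1,\dots,x_6)$ have trace zero and decreasing entries, and put $x_I=\sum_{i\in I}x_i$. The $K$-finite coefficients of the oscillator representation at $\exp x$ are $O(\exp(-\frac12\sum\abs{x_I}))$, where the sum is over the ten triples $I$ containing $1$. Take the sign $-$ for $I=\{1,4,6\}$ and $\{1,5,6\}$, and the sign $+$ for the other eight. This gives
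\[
\sum\abs{x_I}\geq3x_1+x_2+x_3-x_4-x_5-3x_6\geq\rho_M(x),
\]
where $\rho_M$ is the half sum of the positive roots of $M$. So the coefficients of a dense subspace of $\pi|_M$ lie in $L^{4+\epsilon}(M)$, and (A) bounds the coefficients of $\pi|_M$ by $\Xi_M^{1/2}$.

Each $X\in\ft$ is the sum of an element of the Lie algebra of $M$ and an element centralizing $M$. The exponential of the latter acts unitarily and preserves the dimensions appearing in (A). Hence $\chi=\frac12\rho_M$ is a decay weight for $\pi$. All roots are Weyl conjugate, and $\rho_M$ has value $5$ on the highest coroot of $M$. So $\chi^+(\theta^\vee)\geq5/2$, and Lemma \ref{le:weight} finishes the proof.\qed

\section{Proof of Theorem \ref{th:sln}}
Clearly (1) implies (2), and (2) implies (3) by Proposition \ref{pr:examples}. Suppose that $H^1(\fn,\cH^\infty)\neq0$ for some $\pi$ without nonzero invariant vectors. We show that $\fn$ is exceptional.

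Apply (C) and Lemma \ref{le:weight} to the roots $x_i-x_{n+1-i}$, $i\leq n/2$. We find that $\kappa_\pi(U)$ is at least the sum of the positive eigenvalues of $H$. If $U$ has Jordan blocks of sizes $n_i$, this gives
\[
\kappa_\pi(U)\geq\sum_i\lfloor n_i^2/4\rfloor\geq\sum_i(n_i-1)=\rank U .
\]
By Theorem \ref{th:main}(1), all elements of $\fn$ have rank at most two. If none has rank two, $\fn$ is of type (I).

So let $(U,Y)$ be any commuting pair in $\fn$ with $\rank U=2$, and apply Theorem \ref{th:main}(2). In case (b), $Z$ would have rank one. The module $\CC^n$ over $\fl_\CC=\mathfrak{sl}(3,\CC)$ would then be the sum of one three dimensional irreducible module and a trivial module. But the complexification of a real representation of $\mathfrak{su}(2,1)$ is self-dual. So we are in case (a), and $m=2$.

There are two Jordan types for $U$.
\begin{itemize}
\item If $U^2=0$, then $H$ has eigenvalues $1,1,-1,-1,0,\dots,0$. So $\fg_j=0$ for $j>2$, and $Y=Y_2$.
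\item If $U^2\neq0$, we may take $H=\diag(2,0,\dots,0,-2)$. Then $\bigoplus_{j>0}\fg_j=\fg_2\oplus\fg_4$ is a Heisenberg algebra with center $\fg_4=\RR\fu_{1,n}$. A subspace of it which does not contain $\fg_4$ is the graph of a linear form over a subspace of $\fg_2$. Since the bracket on $\fg_2$ is nondegenerate, an element of $\exp\fg_2$ conjugates the graph onto that subspace.
\end{itemize}
In both cases the span of $U,Y$ is conjugate to the span of $U,Y_2$. All nonzero nilpotent elements of $\mathfrak{so}(3,1)$ are conjugate. Therefore every nonzero element of $\fn$ commuting with $U$ has the same Jordan type as $U$. In particular the center of $\fn$ contains an element of rank two, and we now take $U$ central. It follows that $\fn\subset\bigoplus_{j\geq2}\fg_j$, and that all nonzero elements of $\fn$ have the same Jordan type.

\smallskip
\noindent\textbf{Case 1: $U^2\neq0$.}
Then $\fn\cap\fg_4=0$. So $\fn$ is abelian, and we may assume $\fn\subset\fg_2$. Write $X\in\fg_2$ as $e_1\otimes\xi+v\otimes e_n^*$, where $v$ is a vector and $\xi$ a covector of the span of $e_2,\dots,e_{n-1}$. Then $XX'=\xi(v')\,\fu_{1,n}$. The bilinear form $\xi(v')$ is symmetric on $\fn$ because $\fn$ is abelian. It is definite because $X^2\neq0$ for $X\neq0$. After conjugating by $\diag(-1,1,\dots,1)$ if necessary, it is positive. So $\fn$ has a basis $X_1,\dots,X_k$ with $\xi_i(v_j)=\delta_{ij}$. Complete $v_1,\dots,v_k$ by a basis of $\bigcap_i\ker\xi_i$. In the new basis of $\RR^n$, $\fn$ has the form (II).

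\smallskip
\noindent\textbf{Case 2: $U^2=0$.}
The eigenvalues of $H$ show that $\RR^n$, as a module over $\fl\cong\mathfrak{sl}(2,\CC)$, is the sum of $\CC^2$ and a trivial module. If $n\geq5$, then $L$ lies in a subgroup $SL(2,\CC)\ltimes\CC^2$ of $SL(5,\RR)$. By Howe--Moore and Lemma \ref{le:mackey}, this contradicts the existence of $\sigma$. So $n=4$, and $\fg_2$ is the space of real $2\times2$ matrices. The nonzero elements of $\fn$ are invertible matrices, so $\dim\fn=2$. Hence $\fn=\fl\cap\fg_2$ is of type (III).\qed

\section{Proof of Theorem \ref{th:division}}
Write $L_0^2(G/\Gamma)=\bigoplus_i\pi_i$, where the $\pi_i$ are irreducible and nontrivial. Since $n$ is odd, $D$ splits over $\RR$ and $GL(n,\RR)=G\times\RR^\times$. As $\Gamma$ is a congruence subgroup, $\pi_i$ is the restriction to $G$ of the real component of an automorphic representation of $D^\times$.

By the global Jacquet--Langlands correspondence \cite{Ba}, this component is also the real component of a discrete automorphic representation of $GL(n)$. Since $n$ is prime, such a representation is cuspidal or one dimensional \cite{MW}. Cuspidal representations are generic, so $\pi_i$ is generic and unitary. By the classification in \cite{Vo}, the real part $\nu=(\nu_1\geq\dots\geq\nu_n)$ of its Langlands parameter satisfies $\nu_j=-\nu_{n+1-j}$ and $\nu_1<1/2$. On the positive chamber, the smooth matrix coefficients of $\pi_i$ are bounded by $C_\epsilon e^{(\nu-\rho)(X)+\epsilon\abs{X}}$ times Sobolev norms \cite[\S15.2]{Wal}.

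Choose a rational $c$ with $\nu_1<c<1/2$. Then
\[
\chi=\rho-c\sum_{j<n/2}(x_j-x_{n+1-j})
\]
is dominant, and is a decay weight for $\pi_i$. By Lemma \ref{le:weight}, for every nilpotent $U\neq0$,
\[
\kappa_{\pi_i}(U)\geq\chi(\theta^\vee)=n-1-2c>n-2 .
\]
For $n\geq5$ this exceeds $2$. For $n=3$ it exceeds $1$, and $\mathfrak{sl}(3,\RR)$ contains neither $\mathfrak{so}(3,1)$ nor $\mathfrak{su}(2,1)$. In both cases Theorem \ref{th:main} gives $H^1(\fn,\pi_i^\infty)=0$ for every unipotent $\fn$ of dimension at least two.

Let $\omega$ be a cocycle of $\fn$ in $\cH=L_0^2(G/\Gamma)$, and let $0\neq U\in\fn$. The expansion of $\omega(U)$ along the $\pi_i$ converges in $\cH^\infty$, and its partial sums lie in $U\cH^\infty$. Each $\pi_i|_S$ is tempered, so Proposition \ref{pr:reg}(3) applies and gives $\omega(U)\in U\cH^\infty$. By Lemma \ref{le:reduce}, $\omega$ is a coboundary.\qed

\begin{thebibliography}{99}
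\bibitem{Ba} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{Co} M. Cowling, \emph{Decay estimates for matrix coefficients of unitary representations of semisimple Lie groups}, J. Funct. Anal. 285 (2023); arXiv:2203.13989.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{Fe} S. L. Fernando, \emph{Lie algebra modules with finite dimensional weight spaces, I}, Trans. Amer. Math. Soc. 322 (1990).
\bibitem{FF} L. Flaminio and G. Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003).
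\bibitem{He} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).
\bibitem{KS1} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994).
\bibitem{KS2} A. Katok and R. Spatzier, \emph{Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions}, Math. Res. Lett. 1 (1994).
\bibitem{La} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.
\bibitem{LZ} J.-S. Li and C.-B. Zhu, \emph{On the decay of matrix coefficients for exceptional groups}, Math. Ann. 305 (1996).
\bibitem{Ma} O. Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000).
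\bibitem{Mi} D. Mieczkowski, \emph{The first cohomology of parabolic actions for some higher-rank abelian groups and representation theory}, J. Mod. Dyn. 1 (2007).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem{Ra} F. A. Ram\'irez, \emph{Cocycles over higher-rank abelian actions on quotients of semisimple Lie groups}, J. Mod. Dyn. 3 (2009).
\bibitem{Rav} D. Ravotti, \emph{Parabolic perturbations of unipotent flows on compact quotients of $SL(3,\RR)$}, Comm. Math. Phys. 371 (2019).
\bibitem{RW} D. Ravotti and D. Wei, \emph{Directional measure rigidity for time-changed first row unipotent actions}, arXiv:2610.03903.
\bibitem{Ro} G. Robertson, \emph{Crofton formulae and geodesic distance in hyperbolic spaces}, J. Lie Theory 8 (1998).
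\bibitem{Sh} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. 152 (2000).
\bibitem{TW} J. Tanis and Z. J. Wang, \emph{Cohomological equation and cocycle rigidity of discrete parabolic actions in some higher rank Lie groups}, arXiv:1809.03021.
\bibitem{Vo} D. Vogan, \emph{The unitary dual of $GL(n)$ over an Archimedean field}, Invent. Math. 83 (1986).
\bibitem{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem{W1} Z. J. Wang, \emph{Cohomological equation and cocycle rigidity of parabolic actions in $SL(n,\RR)$}, arXiv:1211.0777.
\bibitem{W2} Z. J. Wang, \emph{Cohomological equation and cocycle rigidity of parabolic actions in some higher-rank Lie groups}, Geom. Funct. Anal. 25 (2015).
\bibitem{W4} Z. J. Wang, \emph{Cocycle rigidity of abelian partially hyperbolic actions}, arXiv:1703.05879.
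\bibitem{W3} Z. J. Wang, \emph{Local rigidity of weak or no hyperbolicity algebraic actions}, arXiv:1908.10496.
\end{thebibliography}

\end{document}
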